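# Crossing numbers through tree layouts: a subpolynomial approximation for all graphs and an almost linear Hanani–Tutte theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time algorithm that approximates the crossing number of every $n$-vertex graph within a factor $2^{O(\sqrt{\log n\log\log n})}$. The best previous ratio was $2^{O((\log n)^{7/8}\log\log n)}\operatorname{poly}(\Delta)$, where $\Delta$ is the maximum degree. We also prove that a graph drawn with $k$ pairs of independent edges crossing oddly can be redrawn with $k^{1+o(1)}$ crossings. The previous bound was quadratic. Both results come from reducing crossing minimization to the problem of ordering the branches of a tree.

## 1. Introduction

Klawitter, Klesen, Niederer and Wolff [10] minimize crossings in drawings of gene trees inside a species tree. As in tanglegram layout, the task is to order the branches of trees. They prove NP-hardness by reduction from Max-Cut and give heuristics without approximation guarantees.

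The wider question is how well crossings can be minimized in polynomial time. We address it for the unrestricted crossing number, rather than for their geometric model. Up to a subpolynomial factor, the unrestricted problem turns out to be a tree-layout problem, and it reduces to the minimization form of Max-Cut.

Let $G$ be a simple graph. Minimizing over plane drawings of $G$,

- $\operatorname{cr}(G)$ counts crossings;
- $\operatorname{pcr}(G)$ counts pairs of edges that cross;
- $\operatorname{ocr}(G)$ counts pairs of edges that cross an odd number of times;
- $\operatorname{iocr}(G)$ counts pairs of independent (vertex-disjoint) edges that cross an odd number of times.

Thus $\operatorname{iocr}\le\operatorname{ocr}\le\operatorname{pcr}\le\operatorname{cr}$. The Hanani–Tutte theorem [18] says that $\operatorname{iocr}(G)=0$ implies $\operatorname{cr}(G)=0$.

### Previous results

To our knowledge, the following are the best previous bounds.

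**Approximation.** Crossing number is APX-hard [5]. Chuzhoy and Tan [6] achieve the ratio $2^{O((\log n)^{7/8}\log\log n)}\operatorname{poly}(\Delta)$. They note that no nontrivial approximation was known for unrestricted degrees.

**Comparison of crossing numbers.** Pach and Tóth [12] asked how these parameters are related and proved $\operatorname{cr}\le2\operatorname{ocr}^2$. Pelsmajer, Schaefer and Štefankovič showed that $\operatorname{cr}$ and $\operatorname{ocr}$ can differ [13], and that $\operatorname{cr}\le\binom{2\operatorname{iocr}}2$ [14]. Solé Pi [17] proved $\operatorname{cr}=O(\operatorname{pcr}^{3/2})$ and $\operatorname{cr}=O\big(\log n\,(\operatorname{pcr}+\sum_v\deg(v)^2)\big)$.

### New results

Throughout, $\log m$ stands for $\log_2(m+16)$. We write $\eta(m)$ for a bound of the form $2^{O(\sqrt{\log m\log\log m})}$, with an absolute constant that may change between occurrences.

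**Theorem 1.** A randomized polynomial-time algorithm draws any $n$-vertex graph $G$ with an expected number of crossings at most
$$\eta(n)\operatorname{iocr}(G)\le\eta(n)\operatorname{cr}(G).$$

**Theorem 2.** If $\operatorname{iocr}(G)=k$, then $\operatorname{cr}(G)\le k\,\eta(k)$. In particular,
$$\operatorname{cr}\le\operatorname{iocr}^{1+o(1)},\qquad \operatorname{cr}\le\operatorname{ocr}^{1+o(1)},\qquad \operatorname{cr}\le\operatorname{pcr}^{1+o(1)}.$$

The exponent $1$ is best possible.

A *generalized tanglegram* consists of two rooted trees of arbitrary degrees and a simple bipartite graph between their leaf sets. A layout orders the children of every node and places the two resulting leaf sequences on parallel lines. Its cost is the number of crossings between connecting edges. When both trees are stars, this is two-layer crossing minimization with both layers free.

**Theorem 3.** Generalized tanglegram layout with $n$ vertices has a randomized polynomial-time $O(\log^{3/2}n)$-approximation.

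Polylogarithmic ratios were known in special cases, including binary tanglegrams (combine [4] and [1]) and two-layer drawings under degree and density assumptions [16].

### Outline and attribution

Section 3 samples a spanning tree that can be kept uncrossed at small cost. Section 4 relaxes the problem of embedding this tree to two-variable parity equations. Sections 5 and 6 round a solution of these equations to a drawing.

The cluster-and-contract scheme follows [3, 8]. The alternative in Lemma 6, between a flow of small second moment and many crossings, is inspired by the light and bad clusters of [6]; its proof uses Leighton's embedding method [11]. Parity constraints along a tree appear in planarity testing [7] and for binary tanglegrams [4]. Quicksort on tournaments comes from [2].

## 2. Preliminaries

For a vertex set $A$, let $\delta A$ be the set of edges leaving it. We use three known results.

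**(T1) Routing trees** [9], following [15]. Given a connected loopless multigraph with at most $m$ edges, one can compute in polynomial time a tree whose leaves are its vertices, with the following property. Each tree edge defines a cut $A$ of the graph. If a multicommodity demand sends at most $\lambda|\delta A|$ across each of these cuts, then it can be routed fractionally with load at most $\rho\lambda$ on every edge. Here $1\le\rho=O(\log^2m\log\log m)$.

**(T2) Min UnCut** [1]. Given equations $\xi_i=\pm\xi_j$ in $n$ variables with values $\pm1$, the number of violated equations can be minimized within an expected factor $O(\sqrt{\log n})$ in polynomial time.

**(T3)** In every general-position drawing of $K_{3,3}$, some two independent edges cross an odd number of times [18].

### Chains

Give each edge of a multigraph $H$ a reference orientation. A *chain* is an element of $\mathbb Z^{E(H)}$; directed paths and cycles are chains. Given a maximal forest $S$, let $Z_e$ be the fundamental cycle of $e$, oriented along $e$. Put $Z_e=0$ for $e\in S$.

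Let $B$ be a set of unordered pairs of distinct edges. A pair of chains $(p,q)$ **hits** $B$ if
$$(p\wedge q)_{gh}:=p_gq_h-p_hq_g\ne0\qquad\text{for some }\{g,h\}\in B.$$
The following facts are immediate.

- The pair $(p,p)$ never hits $B$.
- If $(\sum_i\pm p_i,\sum_j\pm q_j)$ hits $B$, then some $(p_i,q_j)$ does.
- Suppose an alternating bilinear form, over $\mathbb Z$ or modulo $2$, vanishes on all pairs of edges outside $B$. If it is nonzero on $(p,q)$, then $(p,q)$ hits $B$.

### Obstructing sets

A *configuration* consists of vertices $u_1,u_2,u_3,v_1,v_2,v_3$ and simple paths $P_{ij}$ from $u_i$ to $v_j$, such that $P_{ij}$ and $P_{kl}$ are vertex-disjoint whenever $i\ne k$ and $j\ne l$. Call these 18 pairs of paths *opposite*.

The set $B$ is **obstructing** if, in every configuration, some opposite pair hits $B$. Supersets of obstructing sets are obstructing.

The independent pairs that cross oddly in any drawing form an obstructing set. To see this, perturb the nine paths of a configuration into a general-position drawing of $K_{3,3}$ and apply (T3).

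## 3. A random spanning tree

**Theorem 4.** Given a multigraph $H$ and a set $D$ of at most $m$ edges, one can sample in polynomial time a maximal forest with the following properties.

**(a)** For each $g\in D$, the expected number of edges $e$ with $g\in Z_e$ is at most $\eta(m)$.

**(b)** For each obstructing set $B$ of pairs from $D$,
$$\mathbb E\,\#\big\{\{e,f\}:(Z_e,Z_f)\text{ hits }B\big\}\le\eta(m)|B|.$$

The distribution does not depend on $B$.

We build the forest in rounds. Each round partitions the current graph into clusters and contracts a spanning tree of each cluster. Uncontracted edges are kept, possibly as loops.

### 3.1 Clusters

Suppose the current graph has $m_0\le m$ non-loop edges. In Sections 3.1 and 3.2 we ignore loops, and vertices incident to no other edges. Fix a rational $\phi\le1/4$ with $\log_2(1/\phi)=\Theta(\sqrt{\log m\log\log m})$. Put $\varepsilon=1/\lceil\log(2m)\rceil$ and $\alpha=\varepsilon/3$.

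Given a partition into clusters, give weight $1$ to edges between clusters and weight $\phi$ to the other edges. Let $w(v)$ be the total weight of the edges at $v$. For a subset $A$ of a cluster, $\delta A$ is taken within that cluster.

**Lemma 5.** In polynomial time one can find a partition into connected clusters, with at most $2\phi m_0$ edges between clusters, such that every cut $A$ of the routing tree of a cluster $C$ satisfies
$$|\delta A|\ge\alpha\min\{w(A),w(C\setminus A)\}.\tag{1}$$

*Proof.* Start with one cluster. As long as some cluster is disconnected or has a cut violating (1), split it accordingly and update the weights.

Let $p=1+\varepsilon$. We claim that $\sum_Cw(C)^p$ never increases. If the two sides have weights $a\le b$ before a split, each gains at most $\alpha a$. The difference $(a+b)^p-(b+\alpha a)^p$ increases with $b$, so it suffices to check $b=a$. That case is the inequality $2(1+\alpha)^p\le2^p$, which follows from $(1+\alpha)^p\le e^{2\varepsilon/3}\le2^\varepsilon$.

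Every cluster has weight at least $\phi$. Hence at the end
$$\sum_Cw(C)\le\phi^{-\varepsilon}(2\phi m_0)^{1+\varepsilon}\le4\phi m_0.$$
Each edge between clusters contributes $2$ to this sum. ∎

### 3.2 A tree in each cluster

Fix a cluster $C$ with at least two vertices, and let $W=w(C)$. Write $B_C$ for the pairs of $B$ consisting of two non-loop edges inside $C$.

**Lemma 6.** There is $\Lambda=(\log m)^{O(1)}$ for which the following holds. One can sample in polynomial time a root $r\in C$ and an acyclic flow $F$ in $C$ that sends $w(v)$ from each vertex $v$ to $r$. For every edge $g$ we have $\mathbb EF(g)\le\Lambda$. Moreover, one of the following holds:

1. $\mathbb EF(g)^2\le\Lambda$ for every edge $g$;
2. $W^2\le\Lambda|B_C|$ for every obstructing set $B$.

*Proof.* Cancelling opposite flows and directed cycles only decreases loads, so we may ignore acyclicity.

By (1) and (T1), the demand $w(u)w(v)/W$ between all ordered pairs has a routing with loads at most $\kappa=2\rho/\alpha$. Let $F^r$ be the part of this routing that ends at $r$, scaled by $W/w(r)$. If some $r$ has $w(r)\ge W/2$, then $F^r\le2\kappa$, and alternative 1 holds.

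Otherwise root the routing tree at a $w$-centroid, which is an internal node. Let $\mathcal L$ be the family of leaf sets below its non-root nodes. Every $A\in\mathcal L$ has $w(A)\le W/2$, and therefore $w(A)\le|\delta A|/\alpha$.

Let $N\in\{1,4,16,\dots\}$ be least with $\sqrt N\ge W/(24\kappa)$. Try to place $N$ tokens on the vertices, allowing several per vertex, so that each $A\in\mathcal L$ receives at most $|\delta A|^2$ tokens. As in Frostman's lemma, the maximum number of tokens equals the minimum of $\sum|\delta A|^2$ over partitions of $C$ into members of $\mathcal L$. Indeed, both quantities satisfy the same bottom-up recursion on the tree.

*Case 1: the tokens can be placed.* Number them so that the tokens in each $A\in\mathcal L$ are consecutive. Divide the sequence recursively into quarters, and call the resulting intervals, including the whole sequence, *blocks*. For each block $I$ with $|I|\ge4$, spread a demand of total value $\sqrt{|I|}$ evenly over $I\times I$.

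A set $A\in\mathcal L$ with $s$ tokens splits at most two blocks of each size. The demand across its cut is therefore at most
$$\sum_{b=4,16,\dots}2\sqrt b\,\min\{1,2s/b\}=O(\sqrt s)=O(|\delta A|).$$
By (T1), the block demands can be routed with loads $f_I$ satisfying $\sum_If_I(g)=O(\rho)$.

Also consider the demand that sends $w(v)/N$ from each vertex $v$ to each token. Across the cut of $A$ it sends at most
$$w(A)+Ws/N\le w(A)+W\sqrt{s/N}\le(1/\alpha+24\kappa)|\delta A|.$$
It therefore has a routing with loads $f_0(g)=O(\rho\kappa)$.

Choose a uniformly random token $\tau$, and let $r$ be its vertex. First spread all the mass evenly over the tokens using $f_0$. Then move it successively from each block $I\ni\tau$ to the quarter containing $\tau$. For this move, use the part of the demand of $I$ that ends in that quarter, scaled by $4W/\sqrt{|I|}$. The resulting flow satisfies
$$F(g)\le f_0(g)+\sum_{I\ni\tau}\frac{4W}{\sqrt{|I|}}f_I(g).$$
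There are $O(\log m)$ terms, and $\Pr[\tau\in I]=|I|/N$. By Cauchy–Schwarz,
$$\mathbb EF(g)^2\le O(\log m)\Big(f_0(g)^2+\frac{16W^2}{N}\sum_If_I(g)^2\Big)=O(\rho^2\kappa^2\log m).$$
This gives alternative 1, and hence also the bound on $\mathbb EF(g)$.

*Case 2: the tokens cannot be placed.* Then $N>1$, and some partition of $C$ into members of $\mathcal L$ satisfies
$$\sum_A|\delta A|^2<N<\frac{W^2}{144\kappa^2}.$$
Choose $r$ with probability $w(r)/W$ and take $F=F^r$. Then $\mathbb EF(g)\le\kappa$.

To prove alternative 2, sample six vertices $u_i,v_j$ independently from $w/W$. Given these, sample the nine simple paths $P_{ij}$ independently from the all-pairs routing. Each path uses a given edge with probability at most $\kappa/W$. It meets a part $A$ only if it starts in $A$ or uses $\delta A$, which has probability at most $2\kappa|\delta A|/W$.

Two opposite paths are independent. They therefore intersect with probability at most
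$$\frac{4\kappa^2}{W^2}\sum_A|\delta A|^2\le\frac1{36}.$$
So the nine paths form a configuration with probability at least $1/2$, and in that event some opposite pair hits $B_C$. A union bound gives
$$\tfrac12\le18\cdot2|B_C|(\kappa/W)^2.$$
Thus $W^2\le72\kappa^2|B_C|$. ∎

Given $F$, let each vertex other than $r$ independently choose an outgoing edge, with probability proportional to its flow. Since $F$ is acyclic and all $w(v)$ are positive, the chosen edges form a spanning tree of $C$. Let $p_v$ be its path from $v$ to $r$. Induction along a topological order gives, conditionally on $F$,
$$\sum_vw(v)\Pr[g\in p_v]=F(g).\tag{2}$$

The paths $p_v$ are strongly correlated, but alternation cancels the correlated part.

**Lemma 7.** For every set $B$ of pairs, conditionally on $F$,
$$\sum_{u,v\in C}w(u)w(v)\Pr[(p_u,p_v)\text{ hits }B]\le2\sum_{\{g,h\}\in B_C}F(g)F(h).$$

*Proof.* Expose $p_u$ and $p_v$ by always extending the path whose current endpoint is earlier in the topological order. Stop when the endpoints coincide. Up to this point, the two paths use independent choices.

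Write $p_u=a+c$ and $p_v=b+c$, where $c$ is their common continuation. Given $a$ and $b$, let $c'$ be an independent copy of $c$. Then $a+c'$ and $b+c$ are independent copies of $p_u$ and $p_v$.

Let $\nu(p,q)$ count the ordered pairs $(g,h)$ with $g\in p$, $h\in q$ and $\{g,h\}\in B$. Since $(c,c)$ does not hit $B$,
$$\begin{aligned}
\Pr[(p_u,p_v)\text{ hits }B]&\le\mathbb E[\nu(a,b)+\nu(a,c)+\nu(c,b)]\\
&=\mathbb E[\nu(a,b)+\nu(a,c)+\nu(c',b)]\\
&\le\mathbb E\,\nu(a+c',b+c).
\end{aligned}$$
Multiply by $w(u)w(v)$, sum, and use independence and (2). ∎

### 3.3 Proof of Theorem 4

Consider contracting a rooted forest, and let $p_v$ be the path from $v$ to its root. For a surviving edge $e$ directed from $u$ to $v$, define its lift
$$Le=-p_u+e+p_v,$$
and extend $L$ linearly. If $e$ was already a loop, then $Le=e$. Given $B$, put
$$B'=\big\{\{e,f\}:(Le,Lf)\text{ hits }B\big\}.$$
The identity $Lp\wedge Lq=\sum_{\{e,f\}}(p\wedge q)_{ef}\,Le\wedge Lf$ shows that
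$$(Lp,Lq)\text{ hits }B\quad\Longrightarrow\quad(p,q)\text{ hits }B'.\tag{3}$$
The map $L$ takes a simple path to a simple path between the corresponding roots, within the forest components that the path visits. It therefore takes configurations to configurations. By (3), if $B$ is obstructing, then so is $B'$.

First contract a maximal forest of the edges outside $D$. This step has $B'=B$ and leaves at most $m$ non-loop edges. Then perform rounds until only loops remain. In each round, apply Lemma 5 and contract the random trees of Section 3.2, sampled independently in the different clusters. The number of rounds is
$$R=O\big(1+\log m/\log_2(1/\phi)\big).$$
The contracted edges form a maximal forest. The composite of all the lifts sends a surviving edge $e$ to a cycle consisting of $e$ and forest edges, which must be $Z_e$.

**Proof of (b).** At each stage put $\omega(e)=\phi$ for loops and $\omega(e)=1$ for other edges. Define
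$$\|B\|=\sum_{\{g,h\}\in B}\omega(g)\omega(h).$$
Weights never increase. In a round, $w(v)$ is the total new weight of the current non-loop edges at $v$. Expanding $(Le,Lf)$ therefore gives
$$\|B'\|\le\|B\|+\sum_{e,v}\omega(e)w(v)\,\mathbf 1[(e,p_v)\text{ hits }B]+\sum_{u,v}w(u)w(v)\,\mathbf 1[(p_u,p_v)\text{ hits }B].$$

Condition on the earlier rounds. By (2) and Lemma 6, the first sum has expectation at most $2\Lambda\|B\|$. In the second sum, pairs $u,v$ from different clusters contribute at most $2\Lambda^2\|B\|$ in expectation, by independence. Pairs within a cluster $C$ contribute:

- at most $2\Lambda|B_C|$ under alternative 1, by Lemma 7 and Cauchy–Schwarz;
- at most $W^2\le\Lambda|B_C|$ under alternative 2.

Since $\sum_C|B_C|\le\|B\|$, we obtain $\mathbb E\|B'\|\le7\Lambda^2\|B\|$.

At the end every pair has weight $\phi^2$. By (3), the expectation in (b) is thus at most
$$\phi^{-2}(7\Lambda^2)^R|B|=\eta(m)|B|.$$

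**Proof of (a).** Start with $J=\{g\}$. At each contraction, replace $J$ by the set of edges whose lifts use an edge of $J$. The initial contraction leaves $J$ unchanged. By (2), each round multiplies $\omega(J)$ by at most $1+\Lambda$ in expectation. The final set contains every $e$ with $g\in Z_e$, and its expected size is at most $\phi^{-1}(1+\Lambda)^R=\eta(m)$. ∎

## 4. Tree layouts and parity equations

Let $T$ be a spanning tree of a connected simple graph $G$. Call the other edges *chords*. Cutting every chord at its midpoint turns $G$ into a tree $\widehat T$. The *route* of a chord is the path in $\widehat T$ between its two new leaves.

The *branches* at $v\in V(G)$ are the edges of $\widehat T$ at $v$. The *link* $H_v$ is the multigraph whose vertices are these branches. Each chord routed through $v$ is an edge of $H_v$, joining the two branches that it uses.

A *rotation system* specifies a cyclic order of the branches at every vertex. It embeds $\widehat T$ in a disc with the new leaves on the boundary. Two chords *interlace* if their leaves alternate along the boundary. Reconnecting the chords outside the disc gives a drawing of $G$ with exactly one crossing for each interlacing pair.

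A **sign system** $o$ assigns a value $o_v(a,b,c)\in\{\pm1\}$ to every ordered triple of distinct branches at every vertex $v$. The only requirement is that swapping two arguments changes the sign. A rotation system gives a sign system in which $+1$ means counterclockwise.

Two chords whose routes meet are of one of two kinds. We impose equations on each kind.

- **Path pairs.** The routes share a path from $u$ to $v\ne u$, with first edge $x$ and last edge $y$. The two chords leave this path by $a$ and $b$, respectively, at $u$, and by $c$ and $d$, respectively, at $v$. The equation is
$$o_u(x,a,b)=-o_v(y,c,d).\tag{4}$$
- **Point pairs.** The routes share only a vertex $v$, so the chords are disjoint edges $ab$ and $cd$ of $H_v$. The equations are
$$o_v(a,b,c)=o_v(a,b,d),\qquad o_v(c,d,a)=o_v(c,d,b).\tag{5}$$

A pair is **bad** if it violates one of its equations. For a rotation system, the bad pairs are exactly the interlacing pairs. This is seen by contracting the common part of the two routes; chords with disjoint routes never interlace.

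**Lemma 8.** Let $B$ be the set of independent pairs that cross oddly in a drawing of $G$. There is a sign system $o^*$ such that:

1. if $\{e,f\}$ is bad, then $(Z_e,Z_f)$ hits $B$;
2. for every $v$, the bad point pairs at $v$ form an obstructing set in $H_v$.

*Proof.* Let $\chi(g,h)$ be the number of crossings of distinct edges $g,h$ modulo $2$, and let $\chi(g,g)=0$. Extend $\chi$ bilinearly.

In the rotation system of the drawing, $e$ and $f$ interlace if and only if $\chi(Z_e,Z_f)=1$. To see this, perturb the two cycles into general position. As closed curves in the plane, they cross an even number of times. The crossings that arise from crossings of the drawing have parity $\chi(Z_e,Z_f)$. The others lie along the common part of the routes, and their number is odd exactly when the chords interlace.

Cut the rotation at $v$ into a linear order. Let $s(a,b)=1$ if $a$ precedes $b$, and $s(a,b)=-1$ if $b$ precedes $a$. Identifying branches with edges of $G$, set
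$$t(a,b)=(-1)^{\chi(a,b)}s(a,b),\qquad o_v^*(a,b,c)=-t(a,b)\,t(b,c)\,t(c,a).$$
Thus $o_v^*(a,b,c)$ is the sign given by the rotation, multiplied by $(-1)^{\chi(a,b)+\chi(b,c)+\chi(c,a)}$.

Now group the contribution of adjacent edge pairs to $\chi(Z_e,Z_f)$ by their common vertex. The contribution is:

- zero at an interior vertex of a shared path;
- $\chi(x,a)+\chi(a,b)+\chi(b,x)$ at an end of a shared path;
- $\chi(a,c)+\chi(a,d)+\chi(b,c)+\chi(b,d)$ for a point pair.

These are exactly the parity changes in (4) and (5) on passing from the rotation system to $o^*$. Hence $\{e,f\}$ is bad for $o^*$ if and only if the contribution of independent edge pairs to $\chi(Z_e,Z_f)$ is odd. This proves statement 1.

A point pair $\{ab,cd\}$ is bad exactly when
$$t(a,c)\,t(a,d)\,t(b,c)\,t(b,d)=-1.$$
Take a configuration in $H_v$. Multiplying this expression over all edges $ab$ of $P_{ij}$ and $cd$ of an opposite path $P_{kl}$ leaves
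$$t(u_i,u_k)\,t(u_i,v_l)\,t(v_j,u_k)\,t(v_j,v_l).$$
For fixed $i<k$, multiply over the six choices of $j\ne l$. The first three factors each occur an even number of times, and the last gives $(-1)^3$. There are three choices of $i<k$, so the total product is $-1$. Thus some opposite pair of paths contains a bad point pair, proving statement 2. ∎

## 5. Quicksort on tournaments is stable

A *tournament* $Y$ on a set $U$ says, for any two elements, which comes before the other. It need not be transitive.

Given a priority order on $U$, define a linear order $Q(Y)$ by quicksort. Take the element of first priority as pivot, split the other elements according to their comparisons with it, and recurse on both sides. The sets in the recursive calls are *cells*. Reversing $Y$ reverses $Q(Y)$. Adding elements of last priority does not change the order of the old elements.

A *module* is a set $M$ such that each element outside $M$ comes before all of $M$ or after all of $M$.

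**Lemma 9.** A module $M$ is an interval of $Q(Y)$, ordered as $Q(Y|_M)$. Collapsing $M$ to one element, with the first priority occurring in $M$, commutes with $Q$.

*Proof.* Use induction on $|U|$. If the first pivot is outside $M$, then $M$ stays on one side and induction applies.

Suppose the pivot $p$ lies in $M$. Let $M_-,M_+$ be the parts of $M$ on its two sides, and let $O_-,O_+$ be the corresponding parts of $U\setminus M$. In the left cell, $O_-$ and $M_-$ are modules, with $O_-$ before $M_-$. The right cell is symmetric. By induction the output is
$$Q(O_-),\ Q(M_-),\ p,\ Q(M_+),\ Q(O_+),$$
which proves both statements. ∎

A *probe* is a function $\zeta:U\to\{\pm1\}$. We regard it as an extra element of last priority, which the tournament puts after $e$ exactly when $\zeta(e)=1$. Quicksort places it in a gap of $Q(Y)$.

Let $D\subseteq U$ have size at most $m$. A *$D$-random priority order* lists $U\setminus D$ first in a fixed order, and then lists $D$ in uniformly random order.

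**Lemma 10.** Use a common $D$-random priority order.

**(a)** Suppose two probes differ on $d$ elements, all in $D$. Then only elements of $D$ lie between their positions, and the expected number of these elements is $O(d\log m)$.

**(b)** Suppose $Y$ and $Y'$ differ on $d$ pairs, all contained in $D$. Then $Q(Y)$ and $Q(Y')$ differ on $O(d\log m)$ pairs in expectation.

*Proof.* The pivots outside $D$ act identically in the two runs and leave cells contained in $D$. We may therefore assume $U=D$. By the triangle inequality, we may also assume $d=1$.

Consider a cell of size $s$. Among any $q$ elements, one comes before at least $(q-1)/2$ of the others. Hence fewer than $s/4$ pivots have more than $7s/8$ elements on their left, and likewise on their right. With probability at least $1/2$, both new cells have size at most $7s/8$.

Consequently, any adaptively chosen nested sequence of cells starting at size $s$ has expected length $O(\log s)$ and expected total size $O(s)$.

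For (a), suppose the probes differ at $f$. They separate only if $f$ is the pivot of their common cell. In a cell of size $s$, this has probability at most $1/s$ and puts at most $s$ elements between them. Summing over the sequence of cells gives $O(\log m)$.

For (b), let $\{e,f\}$ be the changed pair. The runs agree until one of these elements is the pivot of a cell containing both. In such a cell of size $s$, this has probability $2/s$.

Suppose $e$ is this pivot. At most $s$ affected pairs involve $f$. On each side of $e$, the two runs differ only by the presence of $f$. They agree on the other elements until $f$ becomes a pivot. In a cell of size $s'$, that event has probability $1/s'$ and affects at most $s'^2$ pairs. The expected number of affected pairs is therefore $O(s)$.

Each cell containing both $e$ and $f$ thus contributes $O(1)$ in expectation, for a total of $O(\log m)$. ∎

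**Proof of Theorem 3.** For every node and every pair of its children, introduce a variable saying which child comes first. These variables compare any two connecting edges with different left endpoints, at the lowest common ancestor of those endpoints. The same holds on the right.

For each pair of independent connecting edges, require the two comparisons to agree. A layout violates as many equations as it has crossings. So (T2) finds an assignment with $K$ violations, where $\mathbb EK=O(\sqrt{\log n})\,\mathrm{OPT}$.

For two edges with a common endpoint, define the missing comparison to equal the comparison on the other side. We obtain tournaments $Y_L,Y_R$ on the connecting edges that differ on $K$ pairs.

The edges below any node of the left tree form a module of $Y_L$. By Lemma 9, $Q(Y_L)$ gives a layout of that tree. Similarly, $Q(Y_R)$ gives a layout of the right tree. Any crossing pair is ordered differently by the two outputs. With common uniformly random priorities, Lemma 10(b) bounds the expected number of crossings by $O(K\log n)$. ∎

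## 6. Rounding a sign system

We return to the setting of Section 4.

**Theorem 11.** Let $o$ be a sign system with $K$ bad pairs, all contained in a set $D$ of at most $m$ chords. From $o$ and $D$ one can sample a rotation system in polynomial time with the following guarantee. For any obstructing sets $B_v$ in the links $H_v$, consisting of pairs from $D$, the expected number of interlacing pairs is at most
$$\eta(m)\Big(K+\sum_v|B_v|\Big).$$

### The algorithm

**Step 1.** Choose one $D$-random priority order on all chords. For every vertex $v$ and branch $x$ at $v$, form the tournament on the other branches in which $a$ comes before $b$ when $o_v(x,a,b)=1$.

Give each neighbour $a$ of $x$ in $H_v$ the priority of the first chord joining $x$ to $a$. Non-neighbours come last. Apply quicksort. Let $\sigma_{v,x}(a,b)=1$ if $a$ precedes $b$ in the output, and let it be $-1$ otherwise.

**Step 2.** Independently of Step 1, apply Theorem 4 to each $H_v$ with the set $D\cap E(H_v)$. This gives a forest $S_v$. Place the branches at $v$ on a circle so that:

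- the edges of $S_v$, drawn as segments, do not cross;
- counterclockwise from each $x$, its neighbours in $S_v$ appear in the order $\sigma_{v,x}$.

Such a placement can be built one component at a time by adding leaves. Every region into which a noncrossing forest cuts the disc contains an arc of the circle, so a new leaf can be inserted in any prescribed angle at $x$.

Output these cyclic orders, and let $\tilde o$ be their sign system.

### The sorted orders agree along paths

**Claim A.** In the notation of (4), the expected number of path pairs with
$$\sigma_{u,x}(a,b)\ne-\sigma_{v,y}(c,d)$$
is $O(K\log m)$.

*Proof.* For a branch $x$ at $u$, consider the chords whose routes use $x$. Group them into *$u$-classes* according to their other branch at $u$. We define two tournaments on these chords.

For $Y^{\mathrm{far}}_{u,x}$, follow two chords $e,f$ from $u$ through $x$ until they separate. Suppose they enter the separating vertex $v$ by $y$ and leave it by $c,d$, respectively. Put $e$ before $f$ when $o_v(y,c,d)=-1$.

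The tournament $Y^{\mathrm{near}}_{u,x}$ agrees with $Y^{\mathrm{far}}_{u,x}$ inside each $u$-class. Between classes $a$ and $b$, it puts $a$ first when $o_u(x,a,b)=1$. The classes are modules, so by Lemma 9, $Q(Y^{\mathrm{near}}_{u,x})$ orders them according to $\sigma_{u,x}$.

The two tournaments differ exactly on the bad path pairs whose shared path ends at $u$ with the edge $x$. Each bad pair is counted at two ends. By Lemma 10(b), the near and far outputs differ on $O(K\log m)$ pairs in expectation, summed over all $(u,x)$. It remains to compare the far outputs at the two ends of a shared path.

Fix $u\ne v$, and let $x,y$ be the first and last edges of the path between them. Let $U$ consist of the chords whose routes contain this path. Any other chord through $x$ separates from all of $U$ at the same vertex and in the same way. Hence $U$ is a module of $Y^{\mathrm{far}}_{u,x}$, and similarly of $Y^{\mathrm{far}}_{v,y}$.

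Let $X=Y^{\mathrm{far}}_{u,x}|_U$, and let $X'$ be the reverse of $Y^{\mathrm{far}}_{v,y}|_U$. By Lemma 9, it suffices to compare $Q(X)$ and $Q(X')$ on pairs that differ both in their $u$-class and in their $v$-class. These are the pairs whose shared path is exactly the $u$–$v$ path.

The $v$-classes are modules of $X$, and the $u$-classes are modules of $X'$. Make two modifications:

1. Inside each $v$-class, change $X$ to agree with $X'$.
2. Inside each $u$-class, change $X'$ to agree with the new $X$.

By Lemma 9, neither modification affects the output comparisons that we need. The modified tournaments differ only on bad pairs whose shared path is exactly the $u$–$v$ path. Apply Lemma 10(b) and sum over $\{u,v\}$. ∎

### The sorted orders are nearly realized at each vertex

Fix $v$ and omit it from the subscripts of $o$, $\tilde o$ and $\sigma$. Let $K_v$ be the number of bad point pairs at $v$. Call a pair of edges of $H_v$ *defective* if either

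- they are disjoint and their ends alternate in the output cyclic order, or
- they have the form $xa,xb$ with $a\ne b$ and $\tilde o(x,a,b)\ne\sigma_x(a,b)$.

**Claim B.** The expected number of defective pairs at $v$ is at most $\eta(m)(K_v+|B_v|)$.

*Proof.* Define an alternating bilinear form $\Omega$ on the chains of $H_v$ by
$$\Omega(x\to a,\ x\to b)=\sigma_x(a,b)\qquad(a\ne b).$$
It is zero on disjoint or parallel edges. We first show that it differs in few entries from a form that vanishes when its second argument is a cycle.

For $e=(x\to a)$, put $h_e(x)=h_e(a)=0$ and
$$h_e(b)=\sigma_x(a,b)-\sigma_a(x,b)-o(x,a,b)\qquad(b\ne x,a).$$
Reversing $e$ negates $h_e$. Define a bilinear form $M$ by
$$M(e,\ b\to c)=\Omega(e,\ b\to c)-h_e(c)+h_e(b).$$
By telescoping,
$$M(p,z)=\Omega(p,z)\qquad\text{for every chain }p\text{ and cycle }z.\tag{6}$$

*The support of $M$.* The form $M$ vanishes on equal or parallel edges. For other adjacent edges,
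$$M(x\to a,\ a\to b)=o(x,a,b)-\sigma_x(a,b).$$
Suppose $M(e,f)\ne0$, and write $f=bc$. Then either $\{e,f\}$ is a bad point pair, or we can write $e=xa$ with $x\notin\{b,c\}$ so that one of the following holds:
$$\begin{aligned}
&a\notin\{b,c\}\ \text{ and }\ \sigma_x(a,b)\ne\sigma_x(a,c);\\
&a=b\ \text{ and }\ \sigma_x(b,c)\ne o(x,b,c);\\
&a=c\ \text{ and }\ \sigma_x(c,b)\ne o(x,c,b).
\end{aligned}\tag{7}$$

Fix $x$ and $f=bc$. Define a probe for $Y^{\mathrm{near}}_{v,x}$ by
$$\zeta_b(xa)=\begin{cases}o(x,a,b),&a\ne b,\\ o(x,b,c),&a=b.\end{cases}$$
Define $\zeta_c$ by exchanging $b$ and $c$. The two probes agree on the classes $b$ and $c$. By (5), they differ only on chords that form a bad point pair with $f$.

The class $b$, possibly empty, forms a module together with $\zeta_b$, and the other classes remain modules. Lemma 9 therefore determines the position of $\zeta_b$:

- for $a\ne b$, a chord $xa$ precedes it exactly when $\sigma_x(a,b)=1$;
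- a chord $xb$ precedes it exactly when $o(x,b,c)=1$.

The same holds for $\zeta_c$ with $b$ and $c$ exchanged. Thus the chords satisfying (7) are exactly those between the two probes. Apply Lemma 10(a) and sum over $x$ and $f$. If $f\notin D$, the probes are identical. We obtain
$$\operatorname{supp}M\subseteq D\times D,\qquad \mathbb E|\operatorname{supp}M|=O(K_v\log m).\tag{8}$$

*Comparison with the output.* Cut the output cyclic order into a linear order. Let $s(a,b)=\pm1$ be its comparison function, with $s(a,a)=0$. Define
$$\widetilde\Omega(a\to b,\ c\to d)=s(b,d)-s(b,c)-s(a,d)+s(a,c).$$
This form vanishes when either argument is a cycle. It equals $\tilde o(x,a,b)$ on $(x\to a,\ x\to b)$ for $a\ne b$. On disjoint edges, it is nonzero exactly when their ends alternate. Thus the defective pairs are exactly those on which $\widetilde\Omega\ne\Omega$.

By Step 2, the two forms agree on pairs of edges of $S_v$. Let $Z_e$ now denote fundamental cycles of $S_v$. Since $e-Z_e$ is supported on $S_v$,
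$$\widetilde\Omega(e,f)=\widetilde\Omega(e-Z_e,f-Z_f)=\Omega(e-Z_e,f-Z_f).$$
Using (6) and the alternation of $\Omega$, we get
$$\widetilde\Omega(e,f)-\Omega(e,f)=-M(e,Z_f)+M(f,Z_e)+\tfrac12(M-M^{\mathsf T})(Z_e,Z_f).\tag{9}$$

Condition on Step 1. This fixes $M$ and leaves the distribution of $S_v$ unchanged.

If $M(e,Z_f)\ne0$, then $g\in Z_f$ for some $(e,g)\in\operatorname{supp}M$. By Theorem 4(a), the first two terms on the right of (9) are nonzero for at most $\eta(m)|\operatorname{supp}M|$ pairs in expectation.

The form $M-M^{\mathsf T}$ is alternating. The pairs in its support, together with $B_v$, form an obstructing set of pairs from $D$. By Theorem 4(b), the last term is nonzero for at most $\eta(m)(|\operatorname{supp}M|+|B_v|)$ pairs in expectation. Now apply (8). ∎

**Proof of Theorem 11.** An interlacing point pair is defective. An interlacing path pair violates (4) for $\tilde o$. It is therefore defective at one end of its shared path, or it is counted in Claim A. Summing the two claims and using $\sum_vK_v\le K$ proves the theorem. ∎

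## 7. Proofs of the main theorems

We may assume that $G$ is connected. Components can be drawn separately, and the sum of their independent odd crossing numbers is at most $\operatorname{iocr}(G)$.

Fix a drawing attaining $k=\operatorname{iocr}(G)$. Let $B$ be its set of independent pairs that cross oddly. Then $B$ is obstructing and $|B|=k$.

For a spanning tree $T$, let $o^*$ be the sign system of Lemma 8. Let $K^*$ be its number of bad pairs, and let $B_v$ be its set of bad point pairs at $v$. Each $B_v$ is obstructing, and $\sum_v|B_v|\le K^*$.

**Proof of Theorem 1.** The algorithm has three steps.

1. Sample $T$ by Theorem 4 with $D=E(G)$.
2. Apply (T2) to equations (4) and (5), obtaining a sign system $o$.
3. Round $o$ by Theorem 11, with $D$ the set of all chords, and draw the resulting layout.

In step 2 there is one variable for each vertex and unordered triple of its branches, and every equation has the form $\xi_i=\pm\xi_j$. The system has polynomial size.

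By Theorem 4(b) and Lemma 8, $\mathbb EK^*\le\eta(n)k$. The sign system $o^*$ violates at most $2K^*$ equations. Hence, given $T$, the expected number of bad pairs of $o$ is $O(\sqrt{\log n})K^*$.

Apply the guarantee of Theorem 11 with the sets $B_v$, which the algorithm does not need to know. The expected number of crossings is at most
$$\eta(n)\big(O(\sqrt{\log n})+1\big)\,\mathbb EK^*\le\eta(n)\,k.\qquad∎$$

**Proof of Theorem 2.** Apply Theorem 4 with $D$ consisting of the at most $2k$ edges that occur in $B$. By Lemma 8, some spanning tree has $K^*\le k\,\eta(k)$.

For this tree, apply Theorem 11 to $o=o^*$, now with $D$ consisting of the at most $2K^*$ chords that occur in bad pairs. Some rotation system has at most $2K^*\eta(2K^*)$ interlacing pairs. Hence
$$\operatorname{cr}(G)\le2K^*\eta(2K^*)\le k\,\eta(k).\qquad∎$$

**Remark.** Every loss outside Theorem 4 is polylogarithmic. A polylogarithmic bound in that theorem would give a polylogarithmic approximation for all graphs, and $\operatorname{cr}(G)\le k(\log k)^{O(1)}$. We leave this open.

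## References

1. A. Agarwal, M. Charikar, K. Makarychev, Y. Makarychev. $O(\sqrt{\log n})$ approximation algorithms for Min UnCut, Min 2CNF Deletion, and directed cut problems. STOC 2005.
2. N. Ailon, M. Charikar, A. Newman. Aggregating inconsistent information: ranking and clustering. *J. ACM* 55 (2008).
3. N. Alon, R. Karp, D. Peleg, D. West. A graph-theoretic game and its application to the $k$-server problem. *SIAM J. Comput.* 24 (1995).
4. S. Böcker, F. Hüffner, A. Truss, M. Wahlström. A faster fixed-parameter approach to drawing binary tanglegrams. IWPEC 2009.
5. S. Cabello. Hardness of approximation for crossing number. *Discrete Comput. Geom.* 49 (2013).
6. J. Chuzhoy, Z. Tan. A subpolynomial approximation algorithm for graph crossing number in low-degree graphs. STOC 2022; arXiv:2202.06827.
7. H. de Fraysseix, P. Rosenstiehl. A characterization of planar graphs by Trémaux orders. *Combinatorica* 5 (1985).
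8. G. Goranci, H. Räcke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. SODA 2021.
9. C. Harrelson, K. Hildrum, S. Rao. A polynomial-time tree decomposition to minimize congestion. SPAA 2003.
10. J. Klawitter, F. Klesen, M. Niederer, A. Wolff. Visualizing multispecies coalescent trees: drawing gene trees inside species trees. arXiv:2210.06744.
11. F. T. Leighton. *Complexity Issues in VLSI.* MIT Press, 1983.
12. J. Pach, G. Tóth. Which crossing number is it anyway? *J. Combin. Theory Ser. B* 80 (2000).
13. M. Pelsmajer, M. Schaefer, D. Štefankovič. Odd crossing number and crossing number are not the same. *Discrete Comput. Geom.* 39 (2008).
14. M. Pelsmajer, M. Schaefer, D. Štefankovič. Removing independently even crossings. *SIAM J. Discrete Math.* 24 (2010).
15. H. Räcke. Minimizing congestion in general networks. FOCS 2002.
16. F. Shahrokhi, O. Sýkora, L. Székely, I. Vrťo. On bipartite drawings and the linear arrangement problem. *SIAM J. Comput.* 30 (2001).
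17. O. Solé Pi. Pair crossing number, cutwidth, and good drawings on arbitrary point sets. arXiv:2211.03322.
18. W. T. Tutte. Toward a theory of crossing numbers. *J. Combin. Theory* 8 (1970).
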